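\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TTT}{\mathcal{T}}
\newcommand{\CCC}{\mathcal{C}}
\newcommand{\LLL}{\mathcal{L}}
\newcommand{\HHH}{\mathcal{H}}
\newcommand{\cl}{\overline}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\PMod}{PMod}
\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\PSL}{PSL}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\qed}{\nopagebreak\hfill\rule{2mm}{2.5mm}\par\medskip}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}

\title{An algebraic characterization of holomorphic maps\\ between moduli spaces}
\author{Claude}
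\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every irreducible homomorphism from a pure mapping class group of genus at least three to another mapping class group is induced by a holomorphic or antiholomorphic map of moduli spaces. This answers a question of Antonakoudis, Aramayona and Souto. The proof joins the action of a virtual homomorphism on multitwists to a theorem of Daskalopoulos and Mese on harmonic maps. It follows that irreducible homomorphisms never increase stretch factors. The same method shows that the Birman exact sequence does not virtually split in genus at least three, for any number of punctures.
\end{abstract}

\tableofcontents

\section{Introduction}

A holomorphic map between moduli spaces of Riemann surfaces induces a homomorphism between mapping class groups. If the map is not constant, the homomorphism is irreducible. Antonakoudis, Aramayona and Souto asked whether, in genus at least three, all irreducible homomorphisms arise in this way \cite[Question 1.3]{AAS}. The question proposes a form of superrigidity: a purely algebraic object should determine a geometric one.

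In this paper we show that the answer is yes, up to complex conjugation, with no restriction on the target surface. We also treat homomorphisms defined only on a subgroup of finite index, in every genus. We begin with the definitions.

\head{Surfaces.} Let $S$ be a connected oriented surface of genus $g$ with $n$ punctures, where $3g-3+n\geq 1$. We write $\Mod(S)$ for its mapping class group, $\PMod(S)$ for the subgroup fixing each puncture, and $\TTT(S)$ for its Teichm\"uller space. A {\em curve} is an isotopy class of essential nonperipheral simple closed curves, and $\CCC(S)$ is the set of curves. A {\em multicurve} is a nonempty set of pairwise disjoint curves. The letter $S'$ denotes a second such surface.

\head{Virtual homomorphisms.} A {\em virtual homomorphism} $\phi:\Mod(S)\dashrightarrow\Mod(S')$ is a homomorphism defined on a subgroup $\dom(\phi)$ of finite index. It is {\em irreducible} if its image preserves no multicurve. It is {\em large} if its image contains two pseudo-Anosov elements with no common invariant projective measured foliation; this is usually called ``sufficiently large''. A large $\phi$ is irreducible, its image contains a nonabelian free group, and its restrictions to subgroups of finite index are large. The image of an irreducible $\phi$ which is not large is finite or virtually cyclic \cite{Iv,MP}.

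We say that $\phi$ is {\em Fuchsian} if there is a homomorphism $\psi:\dom(\phi)\to\PSL_2(\R)$, with discrete nonelementary image, such that $\phi(\ker\psi)$ is finite. Up to finite groups, this says that $\phi$ factors through a Fuchsian group.

A map $\sigma:\TTT(S)\to\TTT(S')$ {\em realizes} $\phi$ if
\[ \sigma(h\tau)=\phi(h)\sigma(\tau)\qquad\text{for all } h\in\dom(\phi),\ \tau\in\TTT(S). \]
When $\dom(\phi)=\PMod(S)$, a holomorphic realization is the same thing as a holomorphic map of moduli orbifolds inducing $\phi$. We abbreviate ``holomorphic or antiholomorphic'' to {\em $\pm$holomorphic}.

\medskip

Earlier work classifies homomorphisms or holomorphic maps when the genus $g'$ of the target is bounded in terms of $g$. Aramayona and Souto classified homomorphisms for $g\geq 6$ and $g'\leq 2g-2$ \cite{AS}, and it was deduced in \cite{AAS} that nonconstant holomorphic maps in that range are forgetful maps. De Pool and Souto extended the latter statement to $g\geq 4$ and $g'\leq 3\cdot 2^{g-3}$ \cite{DS}. For large $g'$ there are further homomorphisms, built from covers \cite{ALS}, and no classification is known. De Pool, Huxford, Minahan and Schillewaert have recently obtained rigidity theorems for braid groups and configuration spaces \cite{DHMS}; they recall the question above.

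Our approach has a parallel in complex dynamics. To a postcritically finite branched covering $f$ of the sphere, Pilgrim \cite{Pi} attaches a virtual endomorphism $\phi_f$ of a mapping class group. It is the algebraic counterpart of Thurston's holomorphic pullback map $\sigma_f$. He shows that $\phi_f$ acts on multitwists by a linear map, namely Thurston's linear transformation. With Selinger's extension of $\sigma_f$ to the Weil--Petersson completion \cite{Se}, this linear map records where $\sigma_f$ sends each boundary stratum. Our construction runs in the opposite direction. An abstract virtual homomorphism which acts linearly on multitwists prescribes where the strata must go, and this is enough to construct its pullback map.

\head{Twists.} Let $T_\gamma$ be the left Dehn twist about $\gamma$. If $\Gamma$ is a multicurve and $w=\sum a_\gamma\gamma\in\Z^\Gamma$, the {\em multitwist} $M_w$ is $\prod T_\gamma^{a_\gamma}$. These elements form a free abelian group $\Tw(\Gamma)$. We say that $\phi$ {\em preserves twists} if for each curve $\gamma$ there is $k\geq1$ such that $T_\gamma^k\in\dom(\phi)$ and $\phi(T_\gamma^k)$ is a multitwist $M_w$, possibly trivial. The formula $\LLL_\phi(\gamma)=w/k$ then defines a linear map
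\[ \LLL_\phi:\Q[\CCC(S)]\to\Q[\CCC(S')]. \]
For $\phi=\phi_f$, this is Thurston's linear transformation \cite{Pi}.

\head{Results.} The following answers the question of \cite{AAS}.

\begin{thm}\label{thm:main}
Suppose $S$ has genus at least $3$. Every irreducible homomorphism $\phi:\PMod(S)\to\Mod(S')$ is realized by a $\pm$holomorphic map $\TTT(S)\to\TTT(S')$. If the image of $\phi$ is infinite, this map is unique.
\end{thm}

We derive it from a characterization which holds in every genus.

\begin{thm}\label{thm:virtual}
Let $\phi:\Mod(S)\dashrightarrow\Mod(S')$ be large and not Fuchsian. Then $\phi$ is realized by a $\pm$holomorphic map if and only if it preserves twists, and in that case the map is unique.
\end{thm}

By a theorem of Bridson \cite{Br}, recalled as Lemma \ref{lemma:bridson}, every virtual homomorphism preserves twists when $S$ has genus at least $3$.

\head{Remarks.}
\begin{enumerate}
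\item Antiholomorphic maps must be allowed, since conjugation by an orientation-reversing homeomorphism is an irreducible homomorphism. Composing $\phi$ with such a conjugation exchanges the two cases.
\item Fuchsian homomorphisms must be excluded from Theorem \ref{thm:virtual}. The mapping class group of the four-punctured sphere has a finite-index subgroup with a closed hyperbolic surface group as a quotient, in which all powers of twists die. That quotient has infinitely many nonconjugate large homomorphisms to $\Mod(S')$. The argument of \S\ref{sec:consequences} shows that only finitely many of them are realized by $\pm$holomorphic maps.
\item The analytic input is a theorem of Daskalopoulos and Mese \cite{DM}, quoted as Theorem \ref{thm:DM}. It builds on work of Siu \cite{Siu}, Schumacher \cite{Sc} and Jost--Yau \cite{JY}. It needs an equivariant map of finite energy, and it gives holomorphy only if the resulting harmonic map has rank at least three. Our task is to supply the first and to analyze the failure of the second. We do not classify the holomorphic maps that occur.
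\end{enumerate}

\head{Applications I: twists and stretch factors.} For a mapping class $f$, let $\log\lambda(f)$ be its translation length in the Teichm\"uller metric. Thus $\lambda(f)$ is the stretch factor if $f$ is pseudo-Anosov.

\begin{cor}\label{cor:consequences}
Suppose $S$ has genus at least $3$.
\begin{enumerate}
\item If $\phi:\PMod(S)\to\Mod(S')$ is irreducible, the coefficients of the vectors $\LLL_\phi(\gamma)$, $\gamma\in\CCC(S)$, are either all nonnegative or all nonpositive.
\item For such $\phi$ we have $\lambda(\phi(f))\leq\lambda(f)$ for every $f\in\PMod(S)$.
\item There are only finitely many conjugacy classes of irreducible homomorphisms $\PMod(S)\to\Mod(S')$.
\end{enumerate}
\end{cor}

Extending the second statement to all virtual homomorphisms turns out to be equivalent to a positive answer, for $S$, to Ivanov's question on virtual first Betti numbers \cite{Iv2}.

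\begin{cor}\label{cor:ivanov}
Suppose $S$ has genus at least $3$. The following are equivalent.
\begin{enumerate}
\item Every finite-index subgroup of $\Mod(S)$ has finite abelianization.
\item For every $S'$, every $\phi:\Mod(S)\dashrightarrow\Mod(S')$ and every $f\in\dom(\phi)$, we have $\lambda(\phi(f))\leq\lambda(f)$.
\end{enumerate}
\end{cor}

\head{Applications II: the Birman exact sequence.} Let $S^+$ be $S$ with one more puncture. Filling in that puncture gives the Birman exact sequence
\[ 1\to\pi_1(S)\to\PMod(S^+)\to\PMod(S)\to1. \]
Chen and Salter \cite{CS} proved that it does not split over any subgroup of finite index when $S$ is closed of genus at least $4$. For the closed surface of genus $2$ it does split virtually, because of the Weierstrass points. We obtain the remaining closed case, genus $3$, and all punctured cases in genus at least $3$.

\begin{thm}\label{thm:birman}
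If $S$ has genus at least $3$ and any number $n\geq0$ of punctures, the Birman exact sequence does not split over any finite-index subgroup of $\PMod(S)$.
\end{thm}

\head{Organization.} In \S\ref{sec:twists} we study the action of $\phi$ on multitwists. In \S\ref{sec:energy} we use it to build an equivariant map of finite energy, and hence a pluriharmonic one. Its uniqueness and its derivative are discussed in \S\ref{sec:pluri}. In \S\ref{sec:ranktwo} we show that it is $\pm$holomorphic unless $\phi$ is Fuchsian. Theorems \ref{thm:main} and \ref{thm:virtual} are proved in \S\ref{sec:proofs}, and the applications in \S\S\ref{sec:consequences} and \ref{sec:birman}.

\head{Conventions.} Groups act on the left, and $H$ always denotes $\dom(\phi)$. Harmonicity, energy and curvature refer to the Weil--Petersson metric on $\TTT(S')$. This metric is real-analytic, K\"ahler and geodesically convex, and it has negative sectional curvature. Its completion $\cl\TTT(S')$ is a complete CAT(0) space. The completion is the union of $\TTT(S')$ and of strata $\TTT_\Gamma$, one for each multicurve $\Gamma$, and its quotient by $\Mod(S')$ is the Deligne--Mumford compactification. See \cite{Wo,HK} for these facts. The rank of a map is the real rank of its derivative.

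\section{Multitwists}\label{sec:twists}

The first two lemmas are due to Bridson \cite{Br}; see also Putman \cite{Pu}. We include the short proofs, because we need the statements for subgroups of finite index.

\begin{lemma}\label{lemma:transfer}
Suppose $S$ has genus at least $3$. Let $\gamma$ be a curve and let $K$ have finite index in the stabilizer of $\gamma$ in $\Mod(S)$. Then every homomorphism $K\to\R$ vanishes on $K\cap\langle T_\gamma\rangle$.
\end{lemma}

\pf Cut $S$ along $\gamma$. Some component $Y$ has genus at least $2$. Let $P$ be the mapping class group of $Y$ relative to its boundary and punctures. It has finite abelianization \cite{Ko}. It maps to the stabilizer of $\gamma$, and a boundary twist $z$, which is central in $P$, maps to $T_\gamma$.

Let $P'<P$ be the preimage of $K$ and let $\chi:P'\to\R$ be a homomorphism. Its composition with the transfer is a homomorphism $P\to\R$, so it is zero. On a central element $z^k\in P'$, this composition has the value $[P:P']\,\chi(z^k)$. Hence $\chi(z^k)=0$. \qed

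\begin{lemma}\label{lemma:bridson}
If $S$ has genus at least $3$, every $\phi:\Mod(S)\dashrightarrow\Mod(S')$ preserves twists.
\end{lemma}

\pf Otherwise there are $\gamma$ and $k$ such that $f=\phi(T_\gamma^k)$ preserves a component $Z$ of the complement of its canonical reduction system and is pseudo-Anosov on $Z$. A finite-index subgroup of the centralizer of $f$, containing $f$, preserves $Z$ and the projective class of the unstable foliation of $f|_Z$. The logarithm of the factor by which it scales this foliation is a homomorphism to $\R$ that is nonzero on $f$. The stabilizer of $\gamma$ centralizes $T_\gamma$. So pulling this homomorphism back by $\phi$ contradicts Lemma \ref{lemma:transfer}. \qed

For the rest of this section, $S$ has any genus and $\phi$ preserves twists. A multitwist $M_w$ determines $w$, so $\LLL_\phi$ is well defined. The next lemma is the abstract form of Pilgrim's formula $\phi_f(M_w)=M_{\LLL_f(w)}$.

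\begin{lemma}\label{lemma:linear}
Let $\Gamma$ be a multicurve in $S$. The union $\phi_*\Gamma$ of the supports of the vectors $\LLL_\phi(\gamma)$, $\gamma\in\Gamma$, is empty or a multicurve. There is $k\geq1$ such that
\[ \phi(M_w)=M_{\LLL_\phi(w)}\qquad\text{for all } w\in k\Z^\Gamma. \]
\end{lemma}

\pf Choose $k$ so that $\phi(T_\gamma^k)$ is defined and is a multitwist for each $\gamma\in\Gamma$. These multitwists commute. If $M_v$ commutes with $M_{v'}$, it permutes the curves in the support of $v'$, so a power of it fixes each of them. A multitwist fixes a curve only if the curves in its support have zero intersection number with that curve \cite{Iv}. This proves the first statement. The second follows because $\phi$ is a homomorphism. \qed

Thus a realization of $\phi$ ought to send $\TTT_\Gamma$ to $\TTT_{\phi_*\Gamma}$. We need only the following consequence.

\begin{lemma}\label{lemma:fixed}
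For each $x\in\cl\TTT(S)$, the group $\phi(H\cap\Stab(x))$ fixes a point of $\cl\TTT(S')$.
\end{lemma}

\pf Let $x\in\TTT_\Gamma$, where we allow $\Gamma=\emptyset$. The group $\Tw(\Gamma)$ has finite index in $\Stab(x)$. By Lemma \ref{lemma:linear}, a finite-index subgroup of $\phi(H\cap\Stab(x))$ lies in $\Tw(\phi_*\Gamma)$, and this group fixes $\TTT_{\phi_*\Gamma}$ pointwise. So $\phi(H\cap\Stab(x))$ has a finite orbit. It fixes the circumcenter of that orbit. \qed

\section{A map of finite energy}\label{sec:energy}

The following notation is in force until the end of \S\ref{sec:proofs}. Choose a torsion-free finite-index subgroup $H'<\Mod(S')$. Choose a torsion-free finite-index normal subgroup $H_0$ of $H$ with $\phi(H_0)\subset H'$. Set
\[ M=\TTT(S)/H_0,\qquad N=\TTT(S')/H',\qquad m=\dim_{\mathbb C}M. \]
Then $M$ is a smooth quasiprojective variety with fundamental group $H_0$, and $N$ is a manifold with fundamental group $H'$. From now on, {\em equivariant} means equivariant for $\phi|_{H_0}$.

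\head{The compactification.} Normalize the Deligne--Mumford compactification in $M$ and resolve singularities equivariantly. This gives a smooth projective variety $\cl M\supset M$ such that $D=\cl M\setminus M$ is a divisor with simple normal crossings. The action of the finite group $H/H_0$ extends to $\cl M$, and $\cl M$ maps continuously to $\cl\TTT(S)/\Mod(S)$.

Fix a K\"ahler form $\omega_0$ on $\cl M$ and a K\"ahler form $\omega$ on $M$ of Poincar\'e type \cite{CG}. The latter means that, near a point where $D=\{z_1\cdots z_k=0\}$, the form $\omega$ is comparable to
\[ \sum_{j\leq k}\frac{i\,dz_j\wedge d\bar z_j}{|z_j|^2\log^2|z_j|}+\sum_{j>k} i\,dz_j\wedge d\bar z_j. \]
It is complete, it has finite volume, and $\omega_0\leq C\omega$ for some constant $C$. After averaging, we may assume that both forms are invariant under $H/H_0$. The {\em energy} of an equivariant map is the integral of its energy density over $(M,\omega)$.

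\begin{lemma}\label{lemma:energy}
If $\phi$ preserves twists, there is an equivariant locally Lipschitz map $u_0:\TTT(S)\to\cl\TTT(S')$ of finite energy.
\end{lemma}

\pf Each $x\in\cl\TTT(S)$ has a $\Stab(x)$-invariant neighborhood which is disjoint from its translates by all other elements of $\Mod(S)$ \cite{HK}. So we can cover $\cl M$ by finitely many polydiscs $U_a$ with the following property. Let $\widetilde U_a$ be the preimage of $U_a\cap M$ in $\TTT(S)$. Then the stabilizer in $H_0$ of each component of $\widetilde U_a$ fixes a point of $\cl\TTT(S)$.

By Lemma \ref{lemma:fixed}, the image of this stabilizer under $\phi$ fixes a point of $\cl\TTT(S')$. Since $U_a\cap M$ is connected, $H_0$ permutes the components of $\widetilde U_a$ transitively. Hence there is an equivariant locally constant map
\[ c_a:\widetilde U_a\to\cl\TTT(S'). \]

Let $\{\chi_a\}$ be a smooth partition of unity on $\cl M$ with $\supp\chi_a\subset U_a$. The distance $d(c_a,c_b)$ descends to a locally constant function on $U_a\cap U_b\cap M$. A divisor does not disconnect a connected open set, so this function extends to a locally constant function on $U_a\cap U_b$. It is therefore bounded on the compact set $\supp\chi_a\cap\supp\chi_b$. Let $R$ be a bound valid for all $a,b$.

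Define $u_0(\tau)$ to be the barycenter of the probability measure
\[ \mu_\tau=\sum_a\chi_a(\tau)\,\delta_{c_a(\tau)}. \]
This map is equivariant. In a complete CAT(0) space, the barycenter is $1$-Lipschitz for the $L^1$ transport distance \cite{St}. For $\tau_1,\tau_2$ close enough to a given point, $\mu_{\tau_1}$ and $\mu_{\tau_2}$ are carried by one set of points $c_a$, of diameter at most $R$. Hence
\[ d(u_0(\tau_1),u_0(\tau_2))\leq R\sum_a|\chi_a(\tau_1)-\chi_a(\tau_2)|. \]
So the local Lipschitz constant of $u_0$ is uniformly bounded with respect to $\omega_0$, and therefore with respect to $\omega$. Since $\omega$ has finite volume, the energy is finite. \qed

A smooth map from a complex manifold to a Riemannian manifold is {\em pluriharmonic} if $\nabla_{\partial_j}\partial_{\bar k}u=0$ for all $j,k$ in holomorphic coordinates. Such a map is harmonic for every K\"ahler metric on its domain. We use the following result from \cite[\S1]{DM}.

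\begin{thm}[Daskalopoulos--Mese]\label{thm:DM}
Let $M$ be a complete K\"ahler manifold of finite volume with finitely generated fundamental group. Let $\rho:\pi_1(M)\to\Mod(S')$ be sufficiently large. Suppose there is a $\rho$-equivariant map $\widetilde M\to\cl\TTT(S')$ of finite energy. Then there is a $\rho$-equivariant harmonic map $\widetilde M\to\cl\TTT(S')$ of finite energy whose image lies in a single stratum, and which is pluriharmonic as a map into that stratum.
\end{thm}

Here $\TTT(S')$ itself counts as a stratum.

\begin{cor}\label{cor:pluri}
If $\phi$ is large and preserves twists, there is an equivariant real-analytic pluriharmonic map $u:\TTT(S)\to\TTT(S')$ of finite energy.
\end{cor}

\pf Apply Theorem \ref{thm:DM} and Lemma \ref{lemma:energy}. The stratum containing the image is invariant under the irreducible group $\phi(H_0)$, so it is $\TTT(S')$. In holomorphic coordinates, $u$ is harmonic for the Euclidean metric. The target metric is real-analytic, and hence so is $u$. \qed

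\section{Pluriharmonic maps}\label{sec:pluri}

In this section $\phi$ is large. The first lemma is the classical uniqueness argument for harmonic maps; compare \cite{SY}.

\begin{lemma}\label{lemma:unique}
There is at most one equivariant harmonic map $u:\TTT(S)\to\TTT(S')$ of finite energy. Such a map has rank at least $2$ at some point, and it realizes $\phi$ on all of $H$.
\end{lemma}

\pf {\bf Rank.} If $u$ were constant, $\phi(H_0)$ would be finite. If the maximal rank of $u$ were $1$, its image would lie in a geodesic, by a theorem of Sampson \cite{Sa}. The group $\phi(H_0)$ would then act properly and isometrically on the maximal extension of this geodesic, and so would be virtually cyclic. Both conclusions contradict largeness.

\smallskip
{\bf Uniqueness.} Let $u$ and $v$ be two such maps. The function $\delta=d(u,v)$ descends to $M$. It is subharmonic, because the distance is convex on $\TTT(S')\times\TTT(S')$. Also $|\nabla\delta|\leq|du|+|dv|$ is square integrable.

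Since $M$ is complete and has finite volume, there are compactly supported cutoff functions $\eta_j\nearrow1$ with $\|\nabla\eta_j\|_2\to0$. Fix $k>0$ and test the inequality $\Delta\delta\geq0$ against $\eta_j^2\min(\delta,k)$. This gives
\[ \int_{\{\delta<k\}}\eta_j^2\,|\nabla\delta|^2\leq 2k\,\|\nabla\eta_j\|_2\,\|\nabla\delta\|_2\longrightarrow0. \]
So $\delta$ is constant.

Suppose the constant is positive. Then $0=\Delta\delta$ is the sum, over an orthonormal frame $e_i$, of the nonnegative numbers obtained by evaluating the Hessian of $d$ on $(du(e_i),dv(e_i))$. Each of them vanishes. By the second variation formula and the negativity of the sectional curvature, each $du(e_i)$ is tangent to the geodesic from $u(\tau)$ to $v(\tau)$. So $u$ has rank at most $1$ everywhere, which we have excluded. Hence $u=v$.

\smallskip
{\bf Equivariance.} Let $h\in H$. Since $h$ normalizes $H_0$ and preserves $\omega$, the map $\phi(h)^{-1}\circ u\circ h$ is again equivariant, harmonic and of finite energy. It therefore equals $u$. \qed

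\begin{cor}\label{cor:unique}
A large virtual homomorphism has at most one $\pm$holomorphic realization.
\end{cor}

\pf A $\pm$holomorphic map $\sigma$ between K\"ahler manifolds is harmonic, so it suffices to check that $\sigma$ has finite energy. By Royden's theorem \cite{Ro}, the Teichm\"uller metric is the Kobayashi metric, and so $\sigma$ does not increase it. The Kobayashi metric of $M$ is at most a constant times the metric of $\omega$, as one sees from the inclusions of punctured polydiscs along $D$. On $\TTT(S')$, the Weil--Petersson metric is at most a constant times the Teichm\"uller metric \cite{Mc2}. Thus $|d\sigma|$ is bounded. \qed

The next lemma is Siu's argument \cite{Siu}. It uses the fact that the Weil--Petersson curvature is {\em strongly negative} \cite{Sc}; see also \cite{DM}. This means that the Hermitian form which the curvature tensor defines on tensors of type $(1,1)$ is nonzero on each nonzero tensor of the form $A\otimes\bar B-A'\otimes\bar B'$.

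\begin{lemma}\label{lemma:siu}
Let $u$ be as in Corollary \ref{cor:pluri}, and suppose that $u$ is not $\pm$holomorphic. Then $u$ has rank at most $2$ everywhere. At each point of rank $2$, the kernel of $du$ is a complex hyperplane.
\end{lemma}

\pf Pluriharmonicity gives
\[ R(\partial_iu,\partial_ju)\,\partial_{\bar k}u=[\nabla_{\partial_i},\nabla_{\partial_j}]\,\partial_{\bar k}u=0. \]
Hence $R\bigl(du(X),du(Y),\cl{du(X)},\cl{du(Y)}\bigr)=0$ for all vectors $X,Y$ of type $(1,0)$. Write $du(X)=a(X)+b(X)$, where $a(X)$ has type $(1,0)$ and $b(X)$ has type $(0,1)$. Both $a$ and $b$ are complex linear. The curvature of a K\"ahler metric sees only the $(1,1)$-part of $du(X)\wedge du(Y)$. So strong negativity yields
\begin{equation}\label{eqn:ab}
a(X)\otimes b(Y)=a(Y)\otimes b(X).
\end{equation}

By hypothesis, neither $a$ nor $b$ vanishes identically. By analyticity, both are nonzero on a dense open set. At a point of this set, choose $X$ with $a(X)\neq0$ and $b(X)\neq0$. Equation (\ref{eqn:ab}) shows that every $a(Y)$ is a multiple of $a(X)$, and that $a(Y)=0$ implies $b(Y)=0$. So $du$ vanishes on a complex hyperplane at that point. The existence of such a hyperplane is a closed condition, so it holds everywhere. \qed

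\section{The case of rank two}\label{sec:ranktwo}

On a compact K\"ahler manifold, harmonic maps of the kind described in Lemma \ref{lemma:siu} factor through Riemann surfaces; see \cite{JY,CT}. Here we prove what we need on the noncompact manifold $M$. Finite energy takes the place of compactness, through the first of the following two results.

\begin{thm}[Bishop \cite{Bi}]\label{thm:bishop}
Let $D$ be an analytic subset of a compact Hermitian manifold $\cl M$. Let $A$ be a closed analytic subset of $\cl M\setminus D$ of pure dimension $k$ and finite $2k$-dimensional volume. Then the closure of $A$ in $\cl M$ is analytic.
\end{thm}

\begin{thm}[Bogomolov--Pirutka--Silberstein \cite{BPS}]\label{thm:BPS}
Given an uncountable collection of pairwise disjoint connected divisors in a normal complex algebraic variety, there is a nonconstant morphism from the variety to a curve which maps each of these divisors to a point.
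\end{thm}

\begin{thm}\label{thm:fuchsian}
Suppose $\phi$ is large and preserves twists. If the map $u$ of Corollary \ref{cor:pluri} is not $\pm$holomorphic, then $\phi$ is Fuchsian.
\end{thm}

\pf If $m=1$, the action of $H$ on the disc $\TTT(S)$ has finite kernel, and there is nothing to prove. So let $m\geq2$. Let $\bar u:M\to N$ be the map induced by $u$. Let $M_2\subset M$ be the open set where $\bar u$ has rank $2$. By Lemmas \ref{lemma:unique} and \ref{lemma:siu}, $M_2$ is nonempty and the rank is at most $1$ off $M_2$. By analyticity, $M_2$ has full measure.

\head{Step 1: almost every level set is algebraic.} Let $\theta$ be the nonnegative $(1,1)$-form given by the Hermitian part of the pullback of the Weil--Petersson metric under $\bar u$. Up to a constant factor, the energy of $\bar u$ with respect to a K\"ahler form $\alpha$ is $\int_M\theta\wedge\alpha^{m-1}$. Since $\theta\geq0$ and $\omega_0\leq C\omega$, the energy is finite with respect to $\omega_0$ as well. For the rest of this step we measure with $\omega_0$.

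By the constant rank theorem, $M_2$ is a countable union of open sets on each of which $\bar u$ is a submersion onto an embedded surface. Let $J>0$ be the product of the two nonzero singular values of $d\bar u$, and let $\HHH^k$ denote Hausdorff measure. The coarea formula gives
\begin{equation}\label{eqn:coarea}
\int_N\HHH^{2m-2}\bigl(M_2\cap\bar u^{-1}(y)\bigr)\,d\HHH^2(y)=\int_{M_2}J\leq\int_M|d\bar u|^2<\infty.
\end{equation}
The rank is at most $1$ on $M\setminus M_2$, so $\HHH^2(\bar u(M\setminus M_2))=0$ by the Sard--Federer theorem \cite[3.4.3]{Fe}.

Call $y\in\bar u(M)$ {\em good} if $\bar u^{-1}(y)$ lies in $M_2$ and has finite volume. We have shown that the other values form a set of $\HHH^2$-measure zero. By the coarea formula again, the preimage of that set has measure zero. So the good level sets fill a set of full measure in $M$. Each has measure zero, and hence there are uncountably many.

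A good level set is a closed submanifold of $M$ of real codimension $2$. Its tangent spaces are complex, by Lemma \ref{lemma:siu}, so it is a complex hypersurface. By Theorem \ref{thm:bishop} and Chow's theorem, it is algebraic.

\head{Step 2: a fibration.} Apply Theorem \ref{thm:BPS} to the connected components of all the good level sets. We obtain a nonconstant morphism $p$ from $M$ to a curve which is constant on each component. Replace the curve by its normalization in the function field of $M$, and then by the image of $M$. Now $p:M\to B$ is a surjection onto a smooth curve, and its general fiber is smooth and connected.

At almost every point, $\ker d\bar u=\ker dp$. By continuity, $d\bar u$ vanishes on $\ker dp$ wherever $dp\neq0$. So $\bar u$ is constant on the general fiber of $p$.

By Lemma \ref{lemma:unique}, each $h\in H$ acts on $M$ preserving $\ker d\bar u$. It therefore permutes the general fibers of $p$. It follows that $p\circ h=\bar h\circ p$ for an automorphism $\bar h$ of $B$.

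\head{Step 3: the Fuchsian group.} For $b\in B$, let $\nu(b)$ be the greatest common divisor of the multiplicities of the components of the fiber over $b$. These numbers make $B$ an orbifold, and each $\bar h$ preserves them. Let $Q$ be the fundamental group of this orbifold and let $F$ be a general fiber. Then the sequence
\begin{equation}\label{eqn:exact}
\pi_1(F)\longrightarrow H_0\longrightarrow Q\longrightarrow1
\end{equation}
is exact. To see this, remove finitely many fibers so that $p$ becomes a locally trivial fibration, and use its homotopy sequence. Putting back a fiber component of multiplicity $e$ kills a meridian, and this meridian maps to the $e$-th power of a loop around the corresponding point of $B$.

The map $\bar u$ induces $\phi|_{H_0}$ on fundamental groups, and it is constant on $F$. By (\ref{eqn:exact}), $\phi|_{H_0}$ factors through $Q$. Since $\phi$ is large, $Q$ is not virtually abelian. So the orbifold $B$ is uniformized by the hyperbolic plane $\mathbb H$.

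Near a point over $b$, and in a coordinate centered at $b$, the map $p$ is the $\nu(b)$-th power of a holomorphic function. As $\TTT(S)$ is simply connected, $p$ lifts to a nonconstant holomorphic map $\tilde p:\TTT(S)\to\mathbb H$. For $h\in H$, there is a unique lift $\psi(h)\in\PSL_2(\R)$ of $\bar h$ such that $\tilde p\circ h=\psi(h)\circ\tilde p$. Then $\psi$ is a homomorphism, and its restriction to $H_0$ is the surjection onto $Q$ in (\ref{eqn:exact}).

The group $\psi(H)$ contains $Q$ with finite index, so it is discrete and nonelementary. Finally, $H_0\cap\ker\psi\subset\ker\phi$, so $\phi(\ker\psi)$ is finite. \qed

\section{Algebraic characterization}\label{sec:proofs}

\noindent{\bf Proof of Theorem \ref{thm:virtual}.} Suppose $\phi$ preserves twists. The map $u$ of Corollary \ref{cor:pluri} realizes $\phi$, by Lemma \ref{lemma:unique}. It is $\pm$holomorphic, by Theorem \ref{thm:fuchsian}. Uniqueness is Corollary \ref{cor:unique}.

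Conversely, suppose a $\pm$holomorphic map realizes $\phi$. It does not increase Teichm\"uller distances, so
\begin{equation}\label{eqn:stretch}
\lambda(\phi(f))\leq\lambda(f)\qquad\text{for all } f\in H.
\end{equation}
By Bers' classification \cite{Be}, $\lambda(f)=1$ exactly when a power of $f$ is a multitwist. So $\phi$ preserves twists. \qed

It remains to dispose of the Fuchsian case for the whole group.

\begin{lemma}\label{lemma:psl}
If $S$ has genus at least $2$, every homomorphism $\psi:\PMod(S)\to\PSL_2(\R)$ has abelian image.
\end{lemma}

\pf The twists about nonseparating curves generate $\PMod(S)$ and are conjugate to one another. Any two nonseparating curves are joined by a chain of nonseparating curves in which neighbors are disjoint. See \cite[Ch.~4]{FM} for these facts. If $\psi$ kills one such twist, it is trivial. Otherwise, recall that commuting is a transitive relation on the nontrivial elements of $\PSL_2(\R)$. So the images of all the generators commute. \qed

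\noindent{\bf Proof of Theorem \ref{thm:main}.} If the image of $\phi$ is finite, it fixes a point of $\TTT(S')$ by Kerckhoff's theorem \cite{Ke}, and a constant map realizes $\phi$.

Suppose the image is infinite. An infinite virtually cyclic group surjects onto $\Z$ or onto the infinite dihedral group, whereas $\PMod(S)$ is perfect in genus at least $3$ \cite{Ko}. So the image is not virtually cyclic. Being irreducible, $\phi$ is therefore large. It is not Fuchsian, by Lemma \ref{lemma:psl}, and it preserves twists, by Lemma \ref{lemma:bridson}. Now apply Theorem \ref{thm:virtual}. \qed

\section{Twists and stretch factors}\label{sec:consequences}

\noindent{\bf Proof of Corollary \ref{cor:consequences}.} Let $\phi$ be irreducible and let $\sigma$ be a realization given by Theorem \ref{thm:main}.

\smallskip
{\bf 1.} Conjugation by an orientation-reversing homeomorphism of $S'$ reverses all twists, so we may assume that $\sigma$ is holomorphic. Consider holomorphic families of Riemann surfaces of finite type over the punctured disc. Whenever the monodromy of such a family is a multitwist, all of its twists have the same handedness, and this handedness is the same for all families \cite{ES}. Orient the generator of the fundamental group of the punctured disc so that these twists are left twists.

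Pinching $\gamma$ gives a holomorphic map from the punctured disc to moduli space with monodromy $T_\gamma^k$, where $k>0$ is as divisible as we like. Its composition with $\sigma$ has monodromy $\phi(T_\gamma^k)=M_{k\LLL_\phi(\gamma)}$. Hence the coefficients of $\LLL_\phi(\gamma)$ are nonnegative.

\smallskip
{\bf 2.} This is inequality (\ref{eqn:stretch}).

\smallskip
{\bf 3.} We use the standard argument for finiteness of holomorphic families; see \cite{Mc1}. Fix $\tau\in\TTT(S)$ and a finite symmetric generating set of $\PMod(S)$. Let $r>0$ bound the Teichm\"uller distance by which the generators move $\tau$. Their images under $\phi$ move $\sigma(\tau)$ by at most $r$. By Wolpert's inequality, these images change hyperbolic lengths on $\sigma(\tau)$ by a factor of at most $e^{2r}$.

Let $\xi$ be the maximal size of a multicurve in $S'$. Choose $\epsilon$ so that distinct curves of length at most $\epsilon$ are always disjoint. Among the $\xi+1$ intervals
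\[ \bigl(\epsilon e^{-2r(j+1)},\ \epsilon e^{-2rj}\bigr],\qquad j=0,\dots,\xi, \]
there is one containing the length of no curve on $\sigma(\tau)$. The curves whose lengths lie below this interval are disjoint, and the image of $\phi$ permutes them. By irreducibility there are none. So the systole of $\sigma(\tau)$ is at least $\epsilon e^{-2r(\xi+1)}$.

By Mumford's compactness theorem, after conjugating $\phi$ we may assume that $\sigma(\tau)$ lies in a compact set which does not depend on $\phi$. The action of $\Mod(S')$ is proper, so only finitely many choices remain for the image of each generator. \qed

\noindent{\bf Proof of Corollary \ref{cor:ivanov}.} Suppose a finite-index subgroup has a homomorphism $\chi$ onto $\Z$. Choose $f$ with $\chi(f)=1$ and a pseudo-Anosov class $f'$ with $\lambda(f')>\lambda(f)$. Then $h\mapsto(f')^{\chi(h)}$ violates the second statement.

Now assume the first statement. Since $\lambda(f^k)=\lambda(f)^k$, we may replace $H$ by any subgroup of finite index. By Ivanov's structure theory \cite{Iv}, we may then assume the following. The image of $\phi$ fixes each curve of a multicurve, possibly empty, and preserves each complementary component $Z$. Regarding $Z$ as a punctured surface, each induced homomorphism $\phi_Z:H\to\Mod(Z)$ is trivial, or else is irreducible with infinite image. The number $\lambda(\phi(f))$ is the maximum of the numbers $\lambda(\phi_Z(f))$.

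Infinite virtually cyclic groups and finitely generated nonelementary Fuchsian groups have finite-index subgroups that surject onto $\Z$. So each nontrivial $\phi_Z$ is large and not Fuchsian. It preserves twists, by Lemma \ref{lemma:bridson}. By Theorem \ref{thm:virtual}, it satisfies (\ref{eqn:stretch}). \qed

\section{The Birman exact sequence}\label{sec:birman}

In this section we prove Theorem \ref{thm:birman} by reducing it to its holomorphic counterpart. That counterpart is due to Hubbard \cite{Hu} for closed surfaces and to Earle and Kra \cite{EK} in general.

\begin{thm}[Hubbard, Earle--Kra]\label{thm:sections}
If $S$ has genus at least $3$, the forgetful map $\pi:\TTT(S^+)\to\TTT(S)$ has no holomorphic section.
\end{thm}

\noindent{\bf Proof of Theorem \ref{thm:birman}.} Suppose $\phi:H\to\PMod(S^+)$ is a splitting over a finite-index subgroup $H<\PMod(S)$.

We first show that $\phi$ is irreducible. If not, then after shrinking $H$ we may assume that $\phi(H)$ fixes a curve $\gamma$ of $S^+$. If $\gamma$ remained essential and nonperipheral in $S$, then $H$ would fix a curve of $S$. This is impossible for a subgroup of finite index. So $\gamma$ bounds a disc containing the new puncture and exactly one old puncture.

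The stabilizer of $\gamma$ in $\PMod(S^+)$ is then a central extension of $\PMod(S)$ by $\langle T_\gamma\rangle$. It contains $\phi(H)\times\langle T_\gamma\rangle$ with finite index. Projection to the second factor contradicts Lemma \ref{lemma:transfer}, applied to $S^+$.

The homomorphism $\phi$ is injective, and $H$ contains $\Z^2$. Hence the image of $\phi$ is not virtually cyclic, and $\phi$ is large. For the same reason $\phi$ is not Fuchsian, since a Fuchsian group contains no $\Z^2$. By Lemma \ref{lemma:bridson} and Theorem \ref{thm:virtual}, $\phi$ has a $\pm$holomorphic realization $\sigma:\TTT(S)\to\TTT(S^+)$.

Both $\pi\circ\sigma$ and the identity are $\pm$holomorphic realizations of the inclusion $H\to\Mod(S)$, which is large. By Corollary \ref{cor:unique}, they are equal. The identity is not antiholomorphic, so $\sigma$ is holomorphic. Thus $\sigma$ is a holomorphic section of $\pi$, contrary to Theorem \ref{thm:sections}. \qed

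\end{document}
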